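\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tok}{\mathrm{tok}}
\newcommand{\pre}{\mathrm{pre}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Gd}{G^{\circ}}

\title{A Dynamic Min-Cost Flow Toolbox:\\
Vertex Sparsifiers for Lengths and Capacities and their Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct dynamic vertex sparsifiers that preserve lengths and capacities
simultaneously. They let us answer min-cost flow queries in undirected graphs
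that undergo both edge insertions and deletions. For polynomially bounded
capacities and lengths, we obtain:
\begin{itemize}
\item a data structure with amortized update and query time $n^{o(1)}$ that,
given $s,t$ and a budget, $n^{o(1)}$-approximates the largest $st$-flow whose
cost is within the budget,
\item a polylogarithmic approximation for the same problem in amortized time
$n^{\delta}$, for any constant $\delta>0$, and
\item extensions to concurrent multi-commodity flows with costs,
length-constrained flows and $\ell_p$-norm flows.
\end{itemize}
To our knowledge, such update times were previously available in the fully
dynamic setting only for capacities alone or for lengths alone. Our data
structures are randomized and assume an oblivious adversary.

We build on an idea of Kyng, Meierhans and Probst Gutenberg for distances. A
step that shrinks the graph by a factor $k$ may spend $\poly(k)$ time per
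update, provided that its recourse does not grow with $k$. We design such a step
for flows. It maintains one low-congestion embedding per capacity scale, and
turns the weight that this embedding puts on large edges into random terminals.
\end{abstract}

\tableofcontents

\section{Introduction}

Vertex sparsifiers are behind many of the fastest dynamic graph algorithms. A
vertex sparsifier replaces a graph by a much smaller one that behaves similarly
on a set of terminals. If it changes slowly, the construction can be iterated
until queries are cheap to answer from scratch.

Two such constructions are by now well understood. For graphs with
\emph{capacities}, dynamic expander hierarchies approximate maximum flows with
subpolynomial update time \cite{GRST21,BCK24}. For graphs with \emph{lengths},
the sparsifiers of Kyng, Meierhans and Probst Gutenberg \cite{KMP24} and of
Haeupler, Long and Saranurak \cite{HLS24} do the same for distances.

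Minimum-cost flow involves both quantities, and the two kinds of sparsifier
cannot simply be combined. The first may route along very long paths, and the
second along edges of very small capacity. Haeupler, Long and Saranurak
\cite{HLS24} name dynamic min-cost multi-commodity flow as a direction for
future work, and suggest that it should be possible in unit-capacity graphs.

In this article, we solve the problem against an oblivious adversary, and we
allow general capacities. To state the result, let a \emph{request} on a vertex
set $S$ be a list of polynomially many commodities $(a,b,x,h)$ with $a,b\in S$.
The request is \emph{$\sigma$-routable} in $G=(V,E,u,l)$ if each commodity can
send $x$ units along $ab$-paths of length at most $\sigma h$, so that the total
load on each edge $e$ is at most $\sigma u(e)$. We say \emph{routable} for
$1$-routable.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with $n$ vertices, initially $m$ edges, and
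capacities and lengths in $[1,\poly(n)]$. Consider a polynomially long sequence
of edge insertions, edge deletions and queries that is fixed in advance. Let
either
\[
\Gamma=e^{O(\log^{19/21}n\log\log n)}\text{ and }
\Theta=e^{O(\log^{20/21}n\log\log n)},
\qquad\text{or}\qquad
\Gamma=(\log n)^{O(1/\delta)}\text{ and }\Theta=n^{\delta}
\]
for a constant $\delta>0$. There is a randomized data structure that answers a
query $S\subseteq V$ with a graph $H_S$ that contains $S$ and has at most
$\Theta|S|$ vertices and edges. With high probability:
\begin{enumerate}
\item every request on $S$ that is routable in $H_S$ is $\Gamma$-routable in
$G$,
\item any given request on $S$ that is routable in $G$, and is chosen
independently of the algorithm's random bits, is $\Gamma$-routable in $H_S$, and
\item initialization takes time $(m+n)\Theta$, an update takes amortized time
$\Theta$, and a query takes amortized time $\Theta|S|$.
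\end{enumerate}
\end{theorem}

Unlike the distance oracles of \cite{KMP24,HLS24}, our data structure is not
deterministic and its time bounds are not worst-case. We leave both
strengthenings open.

\subsection{Roadmap}
Section~\ref{sec:apps} states the applications of Theorem~\ref{thm:main},
Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:overview}
explains the ideas. After the preliminaries, Section~\ref{sec:step} gives a
single size-reduction step. Section~\ref{sec:toolbox} iterates this step and
derives the applications.

\subsection{Applications}\label{sec:apps}
The following results use the model of Theorem~\ref{thm:main} and either choice
of $\Gamma$ and $\Theta$. Each holds with high probability. Both choices keep
their form when raised to a constant power, after rescaling $\delta$.

\paragraph{Application \#1: Dynamic Min-Cost Flow.}
The cost of a flow is the sum over the edges of load times length. As in
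\cite{BGS21,HHL24}, we approximate the amount that can be sent within a cost
budget.

\begin{corollary}\label{cor:cost}
Given $r$ pairs $(s_j,t_j)$ with demands $x_j$ and a budget $B$, let
$\mathrm{val}$ be the largest number such that $\mathrm{val}\cdot x_j$ units can
be sent between $s_j$ and $t_j$ for all $j$ simultaneously, within the capacities
and at cost at most $B$. A value in $[\mathrm{val}/(4\Gamma^2),\mathrm{val}]$
can be returned in amortized time $(r\Theta)^{O(1)}$.
\end{corollary}

The returned value is attainable without violating the capacities or the budget.
The polynomial dependence on $r$ comes only from solving a linear program on
$H_S$, and a faster static solver can be used in its place.

For $r=1$ and large capacities, $\mathrm{val}$ is inversely proportional to
$\dist_G(s_1,t_1)$. The conditional lower bounds for distance oracles
\cite{ABF23,JX23} therefore indicate that subpolynomial time requires a
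super-constant approximation factor.

\paragraph{Application \#2: Dynamic Length-Constrained Flow.}
Let $F_h(s,t)$ be the maximum value of an $st$-flow that respects the capacities
and uses only paths of length at most $h$.

\begin{corollary}\label{cor:length}
Given $s,t$ and $h$, a value between $F_h(s,t)/(2\Gamma^2)$ and
$F_{2\Gamma^2h}(s,t)$ can be returned in amortized time $\Theta^{O(1)}$.
\end{corollary}

\paragraph{Application \#3: Dynamic $\ell_p$-Norm Flow.}
Convex costs can be modelled by parallel edges with different capacities and
lengths.

\begin{corollary}\label{cor:lp}
Fix a constant $p\ge1$, and let the edges have weights $w(e)\in[1,\poly(n)]$.
There is a fully dynamic data structure with amortized update and query time
$\Theta^{O(1)}$ that, given $s$ and $t$, approximates the minimum of
$\sum_e w(e)|x_e|^p$ over unit $st$-flows $x$ within a factor $\Gamma^{O(p)}$.
\end{corollary}

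\subsection{Related Work}\label{sec:related}
In graphs that undergo only insertions or only deletions,
$(1+\epsilon)$-approximate min-cost flow for a fixed demand can be maintained in
almost-linear total time \cite{CKL24,BCK24}. Partially dynamic oracles for
all-pairs maximum flow and effective resistance are given in \cite{GKP26}. None
of these algorithms handles both kinds of update.

In fully dynamic graphs, Chen et al.\ \cite{CGH20} approximate maximum flows and
transshipment, as separate problems, in time $n^{2/3+o(1)}$. For capacities
alone, subpolynomial time and approximation were reached in \cite{GRST21,BCK24}.
A polylogarithmic approximation of cuts in time $n^\delta$, against an oblivious
adversary, was obtained in \cite{GHK26}. For lengths alone, the closest results
are \cite{KMP24,HLS24}, and we use their distance oracles as black boxes. In
static graphs, lengths and capacities are handled together by length-constrained
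expander decompositions \cite{HRG22} and low-step flow emulators \cite{HHL24}.

Several of our tools are borrowed.
\begin{itemize}
\item The recursion with recourse independent of the reduction factor, and its
reliance on a low-congestion embedding, follow \cite{KMP24}.
\item Fractional length increases that act as cuts come from \cite{HRG22}.
Representing them by a few vertices resembles the landmarks of \cite{HLS24}.
\item Embedding a router by multiplicative weights \cite{GK07} and a dynamic
distance oracle follows \cite{CKPS23}.
\item Making the boundary of a cluster routable in its parent is the principle
behind the hierarchies of \cite{Rac02,GRST21}.
\item Ball carving with exponential radii is due to Bartal \cite{Bar96}. It was
used under deletions in \cite{CZ20,FGH21}.
\end{itemize}
Our contribution is the treatment of general capacities described below, which
bounds the \emph{number} of changes to the sparsifier however large the deleted
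edges are.

\subsection{Overview}\label{sec:overview}

\paragraph{High-Level Strategy.}
We process $m/k$ operations on a graph of size $m$ and maintain a sparsifier
$H$. The endpoints of an inserted edge become terminals and the edge is copied
into $H$, so the rest of the graph only loses edges. We may spend roughly $mk$
time in total, but may make only $\gamma m/k$ changes to $H$, where $\gamma$
does not depend on $k$. As in \cite{KMP24}, we then recurse on $H$. For
$k\gg\gamma$ the recursion is shallow and all losses stay small.

\paragraph{Unit Capacities.}
Fix a length scale $h$. We partition the vertices into clusters and embed a
sparse router into $G$ for each cluster. The embedding uses approximate shortest
paths for the lengths $l/h+y$, where the weight $y$ grows on heavily used edges.
If a router edge has no short path, we split its cluster. A cluster with an
embedded router can be replaced by a star on its terminals whose edges have
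length $h$. Since the embedding has low congestion, a deletion destroys little
of it.

These stars can carry any path of length at most $h$ between terminals whose
$y$-length is small, because such a path is unlikely to be split. To deal with
the other paths, we sample edges in proportion to $y$ and make their endpoints
terminals.

\paragraph{General Capacities.}
Capacities cause two problems. First, an edge of large capacity can carry most
of the embedding, and the adversary can delete such edges repeatedly. Second, a
terminal of large capacity can saturate many small edges, too many to be
sampled.

We use $O(\log n)$ layers. In layer $i$, each router edge stands for $\varphi_i$
units of flow, and $\varphi_i$ halves from one layer to the next. Capacities are
capped at $k\varphi_i$, which solves the first problem. On capped edges, $y$ no
longer reflects a true bottleneck. However, the total weight of these edges is
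small enough that we can sample them.

On the remaining edges, $y$ does bound the flow that can leave a cluster. We
record this weight by adding \emph{tokens}, which are the nodes of the routers.
The flow that leaves a cluster is then handed to its parent cluster in the next
layer. Only clusters that contain a terminal appear in $H$, which solves the
second problem.

\paragraph{Preparing for Future Paths.}
The sparsifier of \cite{KMP24} lists in advance all paths that it may later
need. A flow can use paths that are far from shortest, so we have no such list.
Instead, we flip a fresh coin whenever a weight grows and draw a fresh radius
whenever a cluster is split. Two martingale arguments show that any fixed path
is preserved, even though the weights depend on earlier random choices.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Standard Definitions.}
Graphs are undirected and may have parallel edges. The \emph{size} of a graph is
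its number of vertices plus edges. Logarithms are to base two. Throughout, $n$
is the number of vertices of the input to Theorem~\ref{thm:main}, and we assume
that it is sufficiently large. \emph{With high probability} (whp.) means with
probability $1-n^{-c}$ for a constant $c$ of our choice. Arithmetic operations
and drawing a random variable take unit time.

We use Ville's inequality: a nonnegative supermartingale that starts at $1$ ever
reaches $x$ with probability at most $1/x$.

\paragraph{Flows.}
A flow assigns nonnegative amounts to paths. Its \emph{congestion} is the
largest ratio of load to capacity. Shortcutting a walk to a simple path
increases neither its length nor any load. We use two further observations.
\begin{itemize}
\item A request is $\sigma$-routable exactly if replacing each $(a,b,x,h)$ by
$(a,b,x/\sigma,\sigma h)$ makes it routable. Hence losses multiply when
sparsifiers are composed.
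\item A routable request can be routed on polynomially many simple paths. To see
this, take a basic solution of the linear program with one variable per path.
\end{itemize}

\paragraph{Distance Oracles.}
An \emph{$(\alpha,\tau)$-oracle} is a deterministic data structure for graphs of
size $\poly(n)$ with positive integer lengths at most $\poly(n)$. It is
initialized in time $\tau$ per vertex and edge, and it processes an edge
insertion or deletion in time $\tau$. Given $a,b$, it returns an estimate in
$[\dist(a,b),\alpha\dist(a,b)]$ in time $\tau$. It can also report an $ab$-path
of length at most $\alpha\dist(a,b)$ in time $\tau$ per edge. Parallel edges can
be handled by subdividing them.

\begin{theorem}[\cite{KMP24,HLS24}]\label{thm:oracle}
There is an $(\alpha,\tau)$-oracle with $\alpha=e^{O(\log^{6/7}n\log\log n)}$
and $\tau=e^{O(\log^{20/21}n\log\log n)}$ \cite{KMP24}. For every constant
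$\delta>0$, there is one with $\alpha=2^{\poly(1/\delta)}$ and
$\tau=n^{O(\delta)}$ \cite{HLS24}.
\end{theorem}

\paragraph{Routers.}
The \emph{router} on positions $1,\dots,N$ joins two positions whenever their
difference is a power of two. Its degrees are $O(\log N)$.

\begin{lemma}\label{lem:router}
Every pair of positions can be assigned a route of at most $\log N+1$ router
edges so that each edge lies on the routes of at most $N$ unordered pairs.
\end{lemma}
\begin{proof}
For $p<p'$, start at $p$ and add the powers of two in the binary expansion of
$d=p'-p$ in increasing order. If this route uses the edge $\{x,x+2^r\}$, then
$p=x-(d\bmod 2^r)$. So an edge is used by at most one pair for each $d$.
\end{proof}

\section{A Fully-Dynamic Flow Sparsifier}\label{sec:step}

This section proves the following theorem, which performs one size reduction.
The factor $\gamma$ does not depend on $k$.

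\begin{theorem}\label{thm:step}
Let $G$ have size at most $m\le\poly(n)$, with capacities and lengths in $[1,U]$
for some $U\le 2^{O(\log^2n)}$. Let $k\le m$ be a power of two. Consider a fixed
sequence of at most $m/k$ operations. Each operation inserts or deletes an edge,
inserts an isolated vertex, or declares a vertex to be a terminal.

Given an $(\alpha,\tau)$-oracle with $\alpha\le n$, and for some
$\gamma=\alpha^2\log^{O(1)}n$, there is a randomized algorithm that maintains a
growing set $T\subseteq V(G)$ and a graph $H$. The set $T$ contains all declared
terminals, $T\subseteq V(H)$, and the following hold whp.
\begin{enumerate}
\item\label{p:recourse} The initial size of $H$ plus the number of its edge
insertions, edge deletions and vertex insertions is at most $\gamma m/k$. Its
capacities and lengths are in $[1,U\poly(n)]$.
\item\label{p:time} The total running time is $mk\tau\gamma^{O(1)}$.
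\item\label{p:sound} At all times, every request on $T$ that is routable in $H$
is $\gamma$-routable in $G$.
\item\label{p:complete} For any fixed time, and any fixed request on the declared
terminals that is routable in $G$ at that time, the request is $\gamma$-routable
in $H$.
\end{enumerate}
\end{theorem}

\subsection{The Algorithm}

Let $\Gd$ be the initial graph without the edges deleted so far. The notation
$\deg(v)$ always refers to the initial graph. Put $\vol(v)=1+\deg(v)$, so the
total volume is at most $2m$. Round $U$ up to a power of two, and let
$\Lambda=\lceil\log(nU)\rceil$. For a sufficiently large constant $C_0$, we set
\begin{align*}
L&=\log(kU), &
\kappa&=\frac1{2+4(L+1)\log(2m)}, &
R&=18/\kappa, &
\rho&=C_0\Lambda R,\\
\Delta&=2\rho(\log(2m)+1), &
D&=\alpha^2\Delta, &
J&=C_0\Lambda, &
\lambda&=C_0\Lambda.
\end{align*}
Thus $L=O(\Lambda)$ and $D=O(\alpha^2\Lambda^4)$. Two more parameters, an integer
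$\beta=O(D\Lambda^7)$ and a bound $N_{\max}=O(D\Lambda^3m)$, are fixed in
Lemma~\ref{lem:tokens}.

\paragraph{Maintaining Layers and Weights.}
For each \emph{layer} $0\le i\le L$, let $\varphi_i=U/2^i$. In layer $i$, an
initial edge $e$ is
\[
\text{\emph{absent} if }u(e)<\varphi_i,\qquad
\text{\emph{thin} if }\varphi_i\le u(e)<k\varphi_i,\qquad
\text{\emph{thick} if }u(e)\ge k\varphi_i.
\]
All edges are thick in layer $L$, since $k\varphi_L=1$. An edge that is not
absent in layer $i$ is not absent in any later layer. Such an edge has a
multiplicity
\[
c_i(e)=\min\{k,\lfloor u(e)/\varphi_i\rfloor\},
\]
a counter that starts at $0$, and a weight $y_i(e)$ that starts at $1/k$ and only
ever doubles. A deleted edge keeps its last weights.

A \emph{scale} is a power of two $h\in[1,2mU]$. The graph $G_{i,h}$ has the
vertices of $\Gd$ and those of its edges that are not absent in layer $i$ and
satisfy $l(e)\le h$. Its lengths are
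\begin{equation}\label{eq:d}
d_{i,h}(e)=\frac{\lceil k\,l(e)/h\rceil}{k}+y_i(e)
\in\Big[\frac{l(e)}h+y_i(e),\ \frac{l(e)}h+2y_i(e)\Big].
\end{equation}
We run an oracle on each $G_{i,h}$, after multiplying the lengths by $k$ to make
them integers.

\paragraph{Maintaining Terminals and Tokens.}
Let $z(e)$ be the sum of $y_i(e)$ over the layers in which $e$ is thick. Whenever
$z(e)$ grows by $x$ and $e$ is not yet \emph{promoted}, we promote $e$ with
probability $1-e^{-\lambda x}$, using a fresh coin. The initial value of $z(e)$
counts as an increase from $0$.

The set $T$ consists of the declared terminals, the inserted vertices, and the
endpoints of all edges that were ever inserted or promoted. From now on we call
all its members terminals.

Each vertex $v$ of $\Gd$ holds
\begin{equation}\label{eq:tok}
\tok(v)=\deg(v)+k\cdot\mathbf 1[v\in T]
+\sum_{e\ni v}\ \sum_{i:\ e\text{ thin in layer }i}\lceil c_i(e)y_i(e)\rceil
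\end{equation}
\emph{tokens}, where $e$ ranges over the initial edges. This number never
decreases. For a vertex set $C$, let $\tok(C)$ be the number of tokens in $C$.
The algorithm aborts if the total number of tokens exceeds $N_{\max}$.

\paragraph{Maintaining Cluster Trees.}
For each scale $h$ and each $j\in\{1,\dots,J\}$, we maintain a \emph{cluster
tree} $(h,j)$. There are $O(\Lambda^2)$ such trees. A tree consists of one
partition of $V(\Gd)$ into \emph{clusters} for each layer. Every cluster of a
layer $i<L$ is contained in a cluster of layer $i+1$, called its \emph{parent}.
Initially each partition has a single cluster. We regard single vertices as the
clusters of layer $-1$.

Each cluster of a layer $i\ge0$ stores its tokens in an array and maintains the
router on this array. A new token is appended. A departing token is overwritten
by the last one, and the router edges at the two affected positions are
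discarded and, where needed, created anew. So each arrival or departure creates
$O(\Lambda)$ router edges.

A router edge is either \emph{pending} or \emph{embedded} along a path of
$G_{i,h}$ between the vertices that hold its two tokens. The path may leave the
cluster. New router edges are pending. When an edge of $\Gd$ is deleted, all
router edges embedded through it become pending again.

After initialization and after each operation, we run
Algorithm~\ref{alg:repair}. All cluster trees share the weights and counters.

\begin{algorithm}[ht]
\caption{$\textsc{Repair}()$}\label{alg:repair}
\While{some router edge is pending}{
  Let it belong to the layer-$i$ cluster $C$ of tree $(h,j)$, with tokens at $a$
  and $b$.\\
  \eIf{the oracle's estimate of $\dist_{G_{i,h}}(a,b)$ is at most
  $\alpha\Delta$}{
    Embed it along a simple $ab$-path $P$ with $d_{i,h}(P)\le D$, obtained from
    the oracle.\\
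    \ForEach{$e\in P$}{
      Increment the layer-$i$ counter of $e$.\\
      \If{the counter is a multiple of $\beta c_i(e)$}{
        Double $y_i(e)$. Update the oracles, promotions and tokens.
      }
    }
  }{
    $\textsc{Carve}(C,a,b)$.
  }
}
Update $H$.
\end{algorithm}

Algorithm~\ref{alg:carve} splits a cluster. There, $B_x(r)$ is the closed ball of
radius $r$ around $x$ in the induced graph $G_{i,h}[C]$.

\begin{algorithm}[ht]
\caption{$\textsc{Carve}(C,a,b)$ for a layer-$i$ cluster $C$ of tree $(h,j)$}
\label{alg:carve}
For $x\in\{a,b\}$, let $r_x\ge0$ be the least multiple of $\rho$ with
$\vol(B_x(r_x+\rho))\le2\vol(B_x(r_x))$.\\
Choose $x\in\{a,b\}$ to minimize $\vol(B_x(r_x+\rho))$.\\
Draw $X$ from the exponential distribution with mean $R$. Abort if $X>\rho$.\\
$B\gets B_x(r_x+X)$.\\
\ForEach{cluster $C'$ of this tree in layers $0,\dots,i$ that meets $B$}{
  Move $C'\cap B$ and its tokens into a new cluster of the same layer.
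}
\end{algorithm}

Empty clusters are discarded. A carve keeps the partitions nested, and it does
not change the parent of any existing cluster in a layer $i\ge 0$.

\paragraph{Maintaining the Sparsifier $H$.}
A cluster is \emph{active} if it contains a terminal. The graph $H$ contains $T$
and a copy of every inserted or promoted edge that is currently in $G$. In
addition, each tree $(h,j)$ contributes:
\begin{itemize}
\item a \emph{hub} vertex for every active cluster in layers $0,\dots,L$, where an
active cluster of layer $-1$ is represented by the terminal itself, and
\item for each $0\le i\le L$ and each active cluster $C'$ of layer $i-1$, a
\emph{link} from $C'$ to its parent. The link has length $h$, and its capacity
lies in
\begin{equation}\label{eq:cap}
[\varphi_i\tok(C'),\ 4\varphi_i\tok(C')].
\end{equation}
\end{itemize}
The capacity is set to $2\varphi_i\tok(C')$ when the link is created. It is reset
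to this value whenever \eqref{eq:cap} fails. The hub of a cluster that stops
being active remains in $H$ as an isolated vertex.

\subsection{Analysis}

\paragraph{Analyzing the Carves.}

\begin{claim}\label{clm:carve}
A carve that does not abort separates $a$ from $b$ and satisfies
$\vol(B)\le\vol(C)/2$. The ball $B$ is found in time $O(\Lambda\vol(B))$. In each
tree and layer, a vertex changes its cluster $O(\Lambda^2)$ times. Whp., no carve
aborts.
\end{claim}
\begin{proof}
Volumes of balls lie in $[1,2m]$, so $r_x\le\rho\log(2m)$ and hence
$r_x+\rho\le\Delta/2$. The estimate exceeded $\alpha\Delta$, so $a$ and $b$ are
at distance more than $\Delta$ in $G_{i,h}$, and also in $G_{i,h}[C]$. The balls
$B_a(r_a+\rho)$ and $B_b(r_b+\rho)$ are therefore disjoint, and $B$ lies in the
smaller one. This gives the first statement.

To find the smaller ball, run Dijkstra's algorithm from both $a$ and $b$ with
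volume limits $1,2,4,\dots$, until one of the two searches completes. This takes
time $O(\Lambda\vol(B_x(r_x+\rho)))$, and
$\vol(B_x(r_x+\rho))\le2\vol(B_x(r_x))\le2\vol(B)$.

Whenever $v\in B$ in a layer-$i$ carve, the volume of its layer-$i$ cluster at
least halves. This happens at most $\log(2m)$ times for each of the $L+1$ layers
of a tree, and $v$ changes clusters at no other time.

Finally, a layer-$i$ carve increases the number of layer-$i$ clusters. So there
are $O(\Lambda^3m)$ carves, and each aborts with probability $e^{-C_0\Lambda}$.
\end{proof}

\paragraph{Analyzing Weights and Tokens.}
Let $W=\sum_i\sum_e c_i(e)y_i(e)$, where $e$ ranges over the initial edges that
are not absent in layer $i$. Let $M$ be the number of times a router edge has
been embedded so far.

\begin{claim}\label{clm:weights}
At most $O(\beta\Lambda c_i(e))$ paths are ever embedded through $e$ in layer
$i$, over all trees. Moreover, $W\le(L+1)m+DM/\beta$.
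\end{claim}
\begin{proof}
By \eqref{eq:d}, a path can use $e$ only while $y_i(e)\le D$. The weight takes
$O(\log(kD))=O(\Lambda)$ values in this range, and $\beta c_i(e)$ paths use $e$ at
each value.

Initially $W\le(L+1)m$, since $c_i(e)\le k$. Doubling $y_i(e)$ adds
$c_i(e)y_i(e)$ to $W$. Charge $y_i(e)/\beta$ to each of the $\beta c_i(e)$ paths
that used $e$ at this weight. A path has $y_i$-length at most $D$ when it is
embedded, so it is charged at most $D/\beta$ in total.
\end{proof}

\begin{claim}\label{clm:promote}
Whp., at all times $k|T|=O(\Lambda(m+W))$.
\end{claim}
\begin{proof}
Let $Y$ be the number of promoted edges and let $Z=\sum_e z(e)$. Thick edges have
multiplicity $k$, so $Z\le W/k$. A coin for an increase $x$ succeeds with
probability at most $\lambda x$. It therefore multiplies $e^{Y}$ by at most
$1+(e-1)\lambda x\le e^{2\lambda x}$ in expectation. Hence $e^{Y-2\lambda Z}$ is
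a supermartingale. By Ville's inequality, whp.\ $Y\le2\lambda Z+O(\Lambda)$ at all
times. The claim follows from $|T|\le2m/k+2Y$ and $k\le m$.
\end{proof}

Tokens create router edges, embedding these increases $W$, and a larger $W$
creates more tokens. The next lemma shows that this feedback dies out.

\begin{lemma}\label{lem:tokens}
For suitable $\beta=O(D\Lambda^7)$ and $N_{\max}=O(D\Lambda^3m)$, whp.\ the
number of tokens never exceeds $N_{\max}$, and
$M=O(\Lambda^6N_{\max}+\beta\Lambda^2m)$.
\end{lemma}
\begin{proof}
Condition on the event of Claim~\ref{clm:promote}. Consider any moment up to and
including the first one, if any, at which the number $N$ of tokens exceeds
$N_{\max}$. Every router edge embedded so far was created while $N\le N_{\max}$.

There are $O(\Lambda^2)$ trees with $O(\Lambda)$ layers each. In each of these
layers a token moves $O(\Lambda^2)$ times by Claim~\ref{clm:carve}, and each move
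creates $O(\Lambda)$ router edges. So there are $O(\Lambda^6N_{\max})$ first-time
embeddings. By Claim~\ref{clm:weights}, a deletion makes $O(\beta\Lambda^2k)$
router edges pending again, and there are at most $m/k$ deletions. This gives the
bound on $M$.

Claim~\ref{clm:weights} now yields
$W=O(D\Lambda^2m+D\Lambda^6N_{\max}/\beta)$. By \eqref{eq:tok} and
Claim~\ref{clm:promote},
\[
N\le2m+k|T|+2W+2(L+1)m
\le C_1\big(D\Lambda^3m+D\Lambda^7N_{\max}/\beta\big)
\]
for a constant $C_1$. Choose $\beta=\lceil2C_1D\Lambda^7\rceil$ and
$N_{\max}=2C_1D\Lambda^3m$. Then $N\le N_{\max}$, so the bound is never exceeded.
\end{proof}

\paragraph{Mapping Flows from $H$ to $G$.}

\begin{lemma}\label{lem:sound}
After each call to \textsc{Repair}, every request on $T$ that is routable in $H$
can be routed in $G$ with congestion $O(\beta\Lambda^2)$, on paths that are
longer by a factor $O(D\Lambda)$.
\end{lemma}
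\begin{proof}
Take a flow of congestion at most $1$ in $H$ on simple paths between terminals.
We replace each path by a random walk in $G$, and we split its flow according to
the distribution of this walk.

Choose independently a uniformly random token in every cluster that the path
visits. For a terminal, this token lies at the terminal itself. Keep the copied
edges. Consider a link from $C'$ to its layer-$i$ parent $C$ in tree $(h,j)$. Both
chosen tokens lie in $C$. Connect them by their route from
Lemma~\ref{lem:router} in the router of $C$, and replace each router edge by its
embedding path. The pieces concatenate to a walk with the original endpoints.

By \eqref{eq:d}, an embedding path has $l$-length at most $Dh$. So a link of
length $h$ is replaced by a walk of length $O(D\Lambda h)$.

By \eqref{eq:cap}, the link from $C'$ sends at most $4\varphi_i/\tok(C)$ units
between any given token of $C'$ and any given token of $C$. The children of $C$
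are disjoint, so every unordered pair of tokens of $C$ exchanges at most
$8\varphi_i/\tok(C)$ units in total. By Lemma~\ref{lem:router}, each router edge
carries at most $8\varphi_i$ units.

By Claim~\ref{clm:weights}, layer $i$ thus puts a load of
$O(\beta\Lambda c_i(e)\varphi_i)=O(\beta\Lambda u(e))$ on an edge $e$. Sum over
the layers, and add $u(e)$ for the copy of $e$.
\end{proof}

\paragraph{Preserving a Fixed Path.}
Fix a time $t$ and a simple path $Q$ that is present in $\Gd$ at time $t$. Both
are chosen independently of the algorithm's random bits. Since $\Gd$ only loses
edges, $Q$ is present at all earlier times as well.

\begin{claim}\label{clm:hit}
Whp., at time $t$, either $Q$ contains a promoted edge or $z(Q)\le1/2$.
\end{claim}
\begin{proof}
Consider the process $e^{\lambda z(Q)}\cdot\mathbf 1[\text{no edge of $Q$ is
promoted}]$, which starts at $1$. An increase $x$ on an edge of $Q$ multiplies it
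by $e^{\lambda x}$ with probability $e^{-\lambda x}$, and by $0$ otherwise. So it
is a martingale, and it reaches $e^{\lambda/2}$ with probability at most
$e^{-\lambda/2}$.
\end{proof}

Let $s$ be an endpoint of $Q$. Define $\pre_i(Q,s)$ to be the longest subpath of
$Q$ starting at $s$ that
\begin{itemize}
\item has no edge absent in layer $i$, and
\item has $y_{i'}$-length at most $1$ for every $i'\ge i$.
\end{itemize}
These \emph{prefixes} shrink over time, and
$\pre_i(Q,s)\subseteq\pre_{i+1}(Q,s)$. If $h\ge l(Q)$, then $\pre_i(Q,s)$ is a
path in $G_{i,h}$, and its length there is at most $3$ by \eqref{eq:d}.

\begin{lemma}\label{lem:pad}
Fix a scale $h\ge l(Q)$. Whp., there is an index $j$ such that the following holds
at time $t$. For both endpoints $s$ of $Q$ and all layers $i$, the prefix
$\pre_i(Q,s)$ lies within one layer-$i$ cluster of tree $(h,j)$.
\end{lemma}
\begin{proof}
Say that tree $(h,j)$ \emph{fails} when the ball of one of its layer-$i$ carves
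contains some but not all vertices of a current prefix $\pre_i(Q,s)$. A tree
that has not failed has the stated property. Indeed, layer-$i$ clusters are split
only by carves in layers $i'\ge i$, and such a carve does not split
$\pre_{i'}(Q,s)\supseteq\pre_i(Q,s)$.

Let $C_i(s)$ be the layer-$i$ cluster of $s$ in tree $(h,j)$. We define a
potential $\Phi_j$. It is $0$ if the algorithm has aborted. Otherwise it is $1$
if the tree has failed. In the remaining case,
\[
\Phi_j=\kappa\Big(1+\sum_{s}\sum_{i=0}^{L}\log\vol(C_i(s))\Big),
\]
where $s$ ranges over the two endpoints of $Q$. By the choice of $\kappa$, this
expression always lies in $[\kappa,1/2]$. Clusters only shrink, so $\Phi_j$ can
increase only when the tree fails.

We show that $\Phi_j$ is a supermartingale. Consider a carve of a layer-$i$
cluster $C$ in this tree before it has failed, and condition on everything that
precedes the drawing of $X$. This determines the center $x$, the radius $r_x$ and
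both prefixes. A prefix that is not contained in $C$ is disjoint from $C$ and is
unaffected.

Suppose that $\pre_i(Q,s)$ lies in $C$, at distance $\xi$ from $x$ in
$G_{i,h}[C]$. All its vertices are then within distance $\xi+3$ of $x$. Define
the events
\[
\mathcal A_s=\{\xi\le r_x+X<\xi+3\},\qquad
\mathcal B_s=\{r_x+X\ge\xi+3\}.
\]
Since $X$ is exponential,
$\Pr[r_x+X\ge\xi]\le e^{3/R}\Pr[\mathcal B_s]$. Therefore
\[
\Pr[\mathcal A_s]\le(e^{3/R}-1)\Pr[\mathcal B_s]\le(6/R)\Pr[\mathcal B_s].
\]
Let $\mathcal A$ and $\mathcal B$ be the unions of these events over the at most
two prefixes in $C$. Then $\Pr[\mathcal A]\le(12/R)\Pr[\mathcal B]$.

The tree can fail only on $\mathcal A$, and then $\Phi_j$ rises by at most $1$.
On $\mathcal B\setminus\mathcal A$, either the algorithm aborts, or some endpoint
$s$ lies in $B$ and $\vol(C_i(s))$ at least halves. In both cases $\Phi_j$ drops
by at least $\kappa$. The expected change is thus at most
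\[
(1+\kappa)\Pr[\mathcal A]-\kappa\Pr[\mathcal B]
\le(18/R-\kappa)\Pr[\mathcal B]=0.
\]

The trees are not independent, because they share the weights. However, a carve
takes place in a single tree and does not increase the potential of any other
tree. Hence $\prod_{j=1}^J\Phi_j$ is also a nonnegative supermartingale, and it
starts at no more than $2^{-J}$. The probability that all $J$ trees fail without
an abort is therefore at most $2^{-J}$. Aborts are unlikely by
Claim~\ref{clm:carve} and Lemma~\ref{lem:tokens}.
\end{proof}

\paragraph{Mapping Flows from $G$ to $H$.}

\begin{lemma}\label{lem:complete}
Fix a time $t$ and a request on the declared terminals that is routable in $G$ at
time $t$. Whp., it can be routed in $H$ with congestion at most $16$, on paths
that are longer by a factor of at most $4(L+1)$.
\end{lemma}
\begin{proof}
Fix a routing $f$ in $G$ on polynomially many simple paths, independently of the
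algorithm. These paths have polynomially many subpaths. By a union bound,
Claim~\ref{clm:hit} and Lemma~\ref{lem:pad} hold for all those subpaths that lie
in $\Gd$, and for all admissible scales.

\underline{Rerouting the segments:}
Cut each path of $f$ at every terminal on it. Inserted and promoted edges have
both endpoints in $T$, so they form segments of their own. We route these on
their copies in $H$.

Any other segment $Q$ is a path in $\Gd$ between terminals $s$ and $s'$ that has
no promoted edge. Thus $z(Q)\le1/2$. Let $h$ be the least scale with
$h\ge l(Q)$, and take the tree $(h,j)$ given by Lemma~\ref{lem:pad}.

All edges are thick in layer $L$, so $y_L(Q)\le z(Q)\le1/2$ and
$\pre_L(Q,s)=Q$. Let $i^*$ be the first layer with $\pre_{i^*}(Q,s)=Q$. This
layer is the same for both endpoints, and $s$ and $s'$ share a layer-$i^*$
cluster. Route the flow of $Q$ along links from $s$ up to the hub of this
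cluster, and then down to $s'$. This uses at most $2(L+1)$ links, each of length
$h<2l(Q)$.

\underline{Links at terminals:}
The segments of $\Gd$ that end at a terminal $v$ carry at most
$U\deg(v)\le\varphi_0\tok(v)$ units in total. By \eqref{eq:cap}, the links at $v$
have congestion at most $1$.

\underline{Links between hubs:}
Consider the link from a cluster $C$ of layer $i\ge0$ to its parent. For each
edge $e$ of $\Gd$, define
\[
g(e)=\mathbf 1[e\text{ is absent in layer }i]
+2\sum_{i'\ge i:\ e\text{ thin in layer }i'}y_{i'}(e).
\]
Suppose that a segment $Q$ uses this link on the side of its endpoint $s$. Then
$s\in C$ and $i<i^*$. So $\pre_i(Q,s)$ is a proper prefix of $Q$, and it lies in
$C$ by our choice of the tree. Let $Q'$ be this prefix together with the next
edge of $Q$. Every edge of $Q'$ has an endpoint in $C$.

We claim that $g(Q')\ge1$. This is clear if $Q'$ has an edge that is absent in
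layer $i$. Otherwise, maximality of the prefix gives $y_{i'}(Q')>1$ for some
$i'\ge i$. The edges that are thick in layer $i'$ contribute at most
$z(Q)\le1/2$ to this sum. Hence the thin edges contribute more than $1/2$, which
proves the claim.

A segment uses the link at most once for each of its endpoints, and $f$ respects
the capacities. The load of the link is therefore at most
$2\sum_e u(e)g(e)$, where $e$ ranges over the edges of $\Gd$ with an endpoint in
$C$. An edge absent in layer $i$ has $u(e)<\varphi_i$. An edge thin in a layer
$i'\ge i$ has $u(e)\le2c_{i'}(e)\varphi_{i'}\le2c_{i'}(e)\varphi_i$. By
\eqref{eq:tok}, the load is at most
\[
2\sum_e\Big(\varphi_i+4\varphi_i\sum_{i':\ e\text{ thin in layer }i'}
c_{i'}(e)y_{i'}(e)\Big)\le8\varphi_i\tok(C).
\]
By \eqref{eq:cap}, the capacity of the link is at least
$\varphi_{i+1}\tok(C)=\varphi_i\tok(C)/2$.
\end{proof}

\paragraph{Analyzing Recourse and Runtime.}

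\begin{proof}[Proof of Theorem~\ref{thm:step}]
By Claim~\ref{clm:carve} and Lemma~\ref{lem:tokens}, whp.\ the algorithm does not
abort. We take $\gamma=D\Lambda^{O(1)}=\alpha^2\log^{O(1)}n$ large enough for the
bounds below. Properties~\ref{p:sound} and~\ref{p:complete} then follow from
Lemmas~\ref{lem:sound} and~\ref{lem:complete}.

\underline{Recourse:}
Every terminal of $\Gd$ holds at least $k$ tokens, so $|T|\le(N_{\max}+m)/k$. The
numbers of inserted and promoted edges are $O(N_{\max}/k)$ as well, by the proof
of Claim~\ref{clm:promote} and the bound on $W$ in Lemma~\ref{lem:tokens}.

Fix a tree and a layer. A hub or link is created only when a vertex becomes a
terminal or a terminal changes its cluster. By Claim~\ref{clm:carve}, this
happens $O(\Lambda^2|T|)$ times.

An active cluster holds at least $k$ tokens. The capacity of its link is reset
only after its number of tokens has doubled or halved, which takes at least $k/2$
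arrivals or departures of tokens. There are $O(\Lambda^2N_{\max})$ such events,
and hence $O(\Lambda^2N_{\max}/k)$ resets. Each edge of $H$ is deleted at most
once. Summing over trees and layers gives
$O(\Lambda^5N_{\max}/k)\le\gamma m/k$ changes in total.

Links have lengths in $[1,2mU]$. Their capacities lie between $k\varphi_L=1$ and
$4UN_{\max}$. This proves Property~\ref{p:recourse}.

\underline{Runtime:}
There are $O(\Lambda^2)$ oracles. Each receives $O(\Lambda m)$ updates, and its
lengths are integers of size $O(kD)$. An embedding path has at most $kD$ edges,
because every edge has length at least $1/k$. Finding and storing all
$M\le m\gamma^{O(1)}$ paths thus takes time $mk\tau\gamma^{O(1)}$. We keep a list
of the paths through each edge, so deletions are handled within the same bound.
By Claim~\ref{clm:carve}, the carves and all movements of vertices and tokens
take time $(m+N_{\max})\Lambda^{O(1)}$. We also keep the number of tokens and
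terminals in each cluster, so $H$ is updated within this bound too. This proves
Property~\ref{p:time}.
\end{proof}

\section{A Toolbox for Dynamic Flow Problems}\label{sec:toolbox}

\subsection{Maintaining a Sparsifier Hierarchy}

We now prove Theorem~\ref{thm:main}. Let $\gamma$ be as in
Theorem~\ref{thm:step}, and let $k\ge4\gamma^2$ be a power of two. A query $S$
counts as $|S|$ operations. An instance has \emph{budget} $m$ if its initial size
plus its number of operations is at most $m$. Its graph then always has size at
most $m$.

\paragraph{Maintaining the Hierarchy.}
Consider an instance with budget $m$, and let $q=\lfloor m/k\rfloor$. If $q=0$,
we only store the graph. Otherwise we divide the operations into \emph{phases}. A
phase ends just before its number of operations would exceed $q$.

At the start of each phase, we initialize Theorem~\ref{thm:step} on the current
graph with fresh random bits. We also create a child instance with budget
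$2\gamma m/k$ on the sparsifier $H$, and we forward all changes of $H$ to it.

\paragraph{The Query Algorithm.}
If $|S|>q$, we return the current graph, whose size is at most $m<k|S|$. Such a
query does not count towards any phase. Otherwise we declare the vertices of $S$
to be terminals, and we return the child's answer to the query $S$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Property~\ref{p:recourse} of Theorem~\ref{thm:step} shows that a child stays
within its budget, including the at most $q$ operations due to forwarded queries.
Budgets shrink by a factor of at least $\sqrt k$ per level, so the recursion has
depth $d=O(\log n/\log k)$. Each level increases $U$ by a factor $\poly(n)$.
Hence $U\le2^{O(\log^2n)}$ on all levels, as required.

Any two consecutive phases contain more than $q\ge m/(2k)$ operations. So an
instance has at most $5k$ phases, and there are $\poly(n)$ phases in the whole
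recursion.

\underline{Correctness:}
The operations given to a child depend only on the input and on the random bits
of its ancestors. Once we condition on these bits, the operations are fixed, so
Theorem~\ref{thm:step} applies to the child. We take a union bound over all
phases.

Composing Property~\ref{p:sound} along the levels gives the first guarantee with
$\Gamma=\gamma^{d}$. For the second, a fixed request that is routable in $G$ is
$\gamma$-routable in $H$ whp. After rescaling by $\gamma$ as in
Section~\ref{sec:prelim}, it is a routable request in $H$ that does not depend on
the child's random bits. Induction on the depth gives the claim.

\underline{Runtime:}
Let $m\cdot\theta(m)$ bound the total time for budget $m$. Returning the graph
itself costs $O(k)$ per operation. So $\theta(m)=O(k)$ for $m<k$, and otherwise
\[
\theta(m)\le k^2\tau\gamma^{O(1)}+10\gamma\cdot\theta(2\gamma m/k).
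\]
It follows that $\theta(m)\le k^2\tau\gamma^{O(d)}$.

To handle a sequence of any polynomial length, let $m_0$ be the current size of
$G$. We run an instance with budget $3m_0$, and restart as soon as it has
processed at least $m_0$ operations. The budget suffices because a query counts
as at most $n\le m_0$ operations. Each instance after the first is paid for by
the operations of its predecessor.

\underline{Parameters:}
With the first oracle of Theorem~\ref{thm:oracle}, we have
$\log\gamma=O(\log^{6/7}n\log\log n)$. Take $\log k=\lceil\log^{20/21}n\rceil$.
Then $d=O(\log^{1/21}n)$, which gives the first pair of bounds.

With the second oracle, $\gamma=\log^{O(1)}n$ for constant $\delta$. Take $k$ to
be a power of two within a factor two of $n^\delta$. Then $d=O(1/\delta)$, so
$\Gamma=(\log n)^{O(1/\delta)}$ and the time is $n^{O(\delta)}$. Dividing $\delta$
by a constant gives the second pair.
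\end{proof}

\subsection{Answering Flow Queries}

\begin{lemma}\label{lem:transfer}
Let $f$ be a flow between vertices of $S$ in one of the graphs $G$ and $H_S$, with
congestion at most $\sigma$ and cost $c$. If $f$ is a flow in $G$, assume that it
is independent of the algorithm's random bits. Whp., the other graph has a flow
that sends the same amounts between the same pairs, with congestion at most
$\Gamma\sigma$ and cost at most $2\Gamma c$.
\end{lemma}
\begin{proof}
Group the paths of $f/\sigma$ by their endpoints and by their length rounded up to
a power of two. The groups form a routable request with
$\sum xh\le2c/\sigma$. Apply Theorem~\ref{thm:main}, and multiply the resulting
flow by $\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cost}]
Query the set $S$ of all $s_j$ and $t_j$. Compute the optimum $\mathrm{val}'$ in
$H_S$ by linear programming. Apply Lemma~\ref{lem:transfer} to an optimal flow in
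either graph, and divide the result by $2\Gamma$. This gives a flow in the other
graph that respects the capacities and the budget. Hence
$\mathrm{val}/(2\Gamma)\le\mathrm{val}'\le2\Gamma\,\mathrm{val}$, and we return
$\mathrm{val}'/(2\Gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
Query $S=\{s,t\}$. By linear programming, compute the largest value $X$ of an
$st$-flow in $H_S$ that respects the capacities and has cost at most $\Gamma hX$.
Theorem~\ref{thm:main} gives $X\ge F_h(s,t)/\Gamma$. At least half of this flow
uses paths of length at most $2\Gamma h$. So Theorem~\ref{thm:main} also gives
$F_{2\Gamma^2h}(s,t)\ge X/(2\Gamma)$. We return $X/(2\Gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lp}]
Let $\mathcal E$ be the optimum, and assume that $s\ne t$ are connected. Some edge
carries at least $1/\poly(n)$ units, so $\mathcal E\ge1/\poly(n)$. We can thus fix
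$K=O(\log n)$ such that $2^{-Kp}\sum_e w(e)\le\mathcal E$ at all times and for all
such pairs.

Replace each edge $e$ by parallel copies $j=0,\dots,K$, where copy $j$ has
capacity $2^{-j}$ and length $w(e)2^{-j(p-1)}$. After uniform rescaling, this is
a valid input for Theorem~\ref{thm:main}. Let $\mathrm{OPT}(\sigma)$ be the least
cost of a unit $st$-flow of congestion at most $\sigma$ in this graph.

An optimal flow $x$ has $|x_e|\le1$ on every edge. Put $|x_e|$ on the copy of
smallest capacity that fits it. This costs at most $2^{p-1}w(e)|x_e|^p$ if the
copy is not the last one, and at most $w(e)2^{-Kp}$ otherwise. Hence
$\mathrm{OPT}(1)\le(2^{p-1}+1)\mathcal E$.

Conversely, if the copies of an edge carry $x_j\le\sigma2^{-j}$, then
\[
\Big(\sum_jx_j\Big)^p\le(K+1)^{p-1}\sum_jx_j^p
\le(\sigma(K+1))^{p-1}\sum_jx_j2^{-j(p-1)}.
\]
Hence $\mathcal E\le(\sigma(K+1))^{p-1}\mathrm{OPT}(\sigma)$.

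Query $S=\{s,t\}$, and compute the least cost $Y$ of a unit $st$-flow of
congestion at most $\Gamma$ in $H_S$. By Lemma~\ref{lem:transfer},
$Y\le2\Gamma\,\mathrm{OPT}(1)$ and $\mathrm{OPT}(\Gamma^2)\le2\Gamma Y$. Since we
may assume $\Gamma\ge\log n$, the value $Y$ is within a factor $\Gamma^{O(p)}$ of
$\mathcal E$. If $s$ and $t$ are not connected in $G$, then they are not connected
in $H_S$ either, and we return $\infty$.
\end{proof}

\end{document}
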